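\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}\newcommand{\cB}{\mathcal B}
\newcommand{\ve}{\varepsilon}\newcommand{\la}{\lambda}\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\nb}{\nabla}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}[section]\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}\newtheorem{defn}{Definition}[section]

\title{Infinite dimensional families of globally dissipative Euler flows with the same initial data}
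\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\ge2$ we find an initial velocity whose set of Euler flows has infinite Hausdorff dimension and infinite covering dimension in the energy space. These flows satisfy the local energy equality and are of class $C^\alpha$ for every $\alpha<1$. Isett had obtained positive Hausdorff dimension for $\alpha<1/15$.

We also measure such sets with the gauges $\exp(-r^{-s})$. The critical exponent of a bounded set of $C^\alpha$ flows is at most $(d+1-\alpha)/\alpha$. The flows from a single initial velocity attain this bound for $d=3$ and $\alpha<1/15$, with or without dissipation. For $d=2$, almost Lipschitz flows attain its limiting value $2$ for a dense set of data. For $d\ge3$ and every $\alpha<1$ we reach $2/\alpha$.
\end{abstract}

\section{Introduction}
This paper concerns the initial value problem for the incompressible Euler equations
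\begin{equation}\label{euler}
\partial_tv+\dv(v\otimes v)+\nb p=0,\qquad \dv v=0
\end{equation}
on $\T^d=(\R/\Z)^d$, $d\ge2$. All our solutions are continuous and satisfy \eqref{euler} as distributions. In the terminology of Isett \cite{I}, a solution is \emph{globally dissipative} when
\[
\cD[v,p]:=\partial_t\frac{|v|^2}2+\dv\Big[\Big(\frac{|v|^2}2+p\Big)v\Big]\le0 .
\]
Its \emph{dissipation measure} is $-\cD[v,p]$, and the \emph{local energy equality} is the case $\cD[v,p]=0$.

Neither condition selects a solution. For $\alpha<1/15$, Isett \cite[Theorems 4, 5]{I} found Cantor families of $C^\alpha$ flows on $\T^3$ with one initial velocity and one dissipation measure, zero or nonzero. Their Hausdorff dimension in $C_tL^2_x$ is positive, and he suggested that it could be made infinite. We prove this in both cases. In the conservative case we do so for all H\"older exponents at once.

\begin{thm}\label{thm:main}
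For each $d\ge2$ there is a family of solutions on $\R\times\T^d$ that have the same value at $t=0$, satisfy the local energy equality, and are bounded in $C^\alpha_{t,x}$ for every $\alpha<1$. For every $T>0$ their restrictions form a compact subset of $C([0,T];L^2)$ of infinite Hausdorff dimension and infinite covering dimension.
\end{thm}

The range of $\alpha$ is optimal, because Lipschitz solutions are determined by their data. Quantitative versions, including the dissipative case, are Theorems \ref{thm:plane}--\ref{thm:three} below.

\subsection{Motivation}
Once uniqueness fails, one can ask how much information the initial velocity leaves undetermined. For a metric space $S$, the \emph{entropy} $H(S,\ve)$ is the logarithm of the least number of sets of diameter at most $\ve$ that cover $S$ \cite{KT}. The \emph{order} $\ord S$ is the supremum of those $s$ for which $S$ has positive Hausdorff measure in the gauge $\exp(-r^{-s})$; compare \cite{Kl}. Positive order implies infinite Hausdorff dimension. Lipschitz maps do not increase the order, and $H(S,\ve)\le C\ve^{-s}$ implies $\ord S\le s$.

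In a $C^\alpha$ flow an eddy of size $\delta$ has speed $\delta^\alpha$ and turnover time $\delta^{1-\alpha}$. Counting the eddies of speed $\ve$ in a unit of space-time suggests the following bound.

\begin{thm}\label{thm:upper}
Let $0<\alpha<1$ and let $\cS$ be a set of solutions on $[0,T]\times\T^d$ that is bounded in $L^\infty_tC^\alpha_x$. In the metric of $C([0,T];L^2)$ we have $H(\cS,\ve)\le C\ve^{-(d+1-\alpha)/\alpha}$ for $\ve\le1$.
\end{thm}

Here the initial data are arbitrary and no energy condition is imposed. The strongest form of nonuniqueness would be that fixing both leaves the exponent unchanged.

\begin{conj}\label{conj}
For $d\ge2$ and $0<\alpha<1$, some bounded family of $C^\alpha$ solutions with common initial data and the local energy equality has order $(d+1-\alpha)/\alpha$.
\end{conj}

\subsection{Previous related results and difficulties}
Bounded nonunique solutions with the local energy equality go back to De Lellis and Sz\'ekelyhidi \cite{DS}. The exponent $1/15$ of \cite{I} was raised to $1/7$ by De Lellis and Kwon \cite{DK}. Giri, Kwon and Novack \cite{GKN} constructed globally dissipative flows with any regularity below $1/3$ on the $L^3$ scale. Cheskidov, Zeng and Zhang \cite{CZZ} obtained infinitely many admissible $C_tL^2_x$ solutions from classes of nearly Lipschitz data. These works use convex integration.

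A second line of work uses instability. Vishik \cite{V} proved nonuniqueness for the forced planar equations. Recently Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ} proved nonuniqueness on $\R^2$ without force; there are now examples with vorticity in every $L^q$, $q<\infty$. So nonuniqueness as such is known for all $\alpha<1$. These results exhibit two solutions. We know of no earlier determination of the size of a solution set.

Our planar construction shares its basic mechanism with this second line, in particular with the arrays of neutral vortices in \cite{HQSZ}. One perturbs the smallest of many vortices, lets the disturbance climb to larger ones, and passes to a limit. The picture is that of Lorenz \cite{Lo}, and indeterminate phases appear in the model of Mailybaev and Raibekas \cite{MR}. We use no theorem from these papers.

\subsubsection{Main difficulties}
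To get infinitely many parameters we run infinitely many cascades of vortices in one fluid. Each strains all the others, and each amplifies arbitrarily small disturbances. Hence we cannot keep some at rest while we vary the others. Moreover, we have almost no information on a vortex after it has broken up. Finally, a small cascade may be displaced by much more than its size, in a way that depends on the solution.

\subsection{Main results and new ideas}
Let $\mathcal X$ be the Fr\'echet space of divergence free fields in $\bigcap_{q<\infty}W^{1,q}(\T^2)$. For $v_0\in\mathcal X$ let $\cS(v_0)$ be the set of solutions on $\R\times\T^2$ that satisfy $v(0)=v_0$, the local energy equality, and $\|\curl v(t)\|_q\le\|\curl v_0\|_q$ for all $t$ and $2\le q<\infty$.

\begin{thm}\label{thm:plane}
For every $v_0\in\mathcal X$, the set $\cS(v_0)$ is bounded in $C^\alpha_{t,x}$ for all $\alpha<1$. For every $T>0$ its restriction to $[0,T]$ is compact and of order at most $2$ in $C([0,T];L^2)$.

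For a dense set of $v_0\in\mathcal X$ and every $T>0$, this restriction has order exactly $2$ and infinite covering dimension. For these data there are times $s_n\downarrow0$ at which $\{v(s_n):v\in\cS(v_0)\}\subset L^2$ already has order $2$.
\end{thm}

\begin{thm}\label{thm:scalar}
Let $d\ge3$ and $0<\alpha<1$. There is a family of solutions on $[0,1]\times\T^d$, bounded in $C^\alpha_{t,x}$, with common initial data and the local energy equality, whose set of values at $t=1$ has order $2/\alpha$ in $L^2$. These solutions depend on two space variables, and no bounded set of $C^\alpha$ functions of two variables has larger order.
\end{thm}

\begin{thm}\label{thm:three}
Let $0<\alpha<1/15$ and $s=(4-\alpha)/\alpha$. There is a family $\cS$ of solutions on $\R\times\T^3$, bounded in $C^\alpha_{t,x}$ and identical for $t\le0$, that is a Cantor set in $C([0,1];L^2)$ with
\[
\ord\cS=s,\qquad c\ve^{-s}\le H(\cS,\ve)\le C\ve^{-s}\quad\text{for small }\ve .
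\]
One may require either that all members satisfy the local energy equality, or that they vanish for $t\ge2$ and are globally dissipative with the same nonzero dissipation measure.
\end{thm}

Thus Conjecture \ref{conj} holds throughout the three dimensional range of \cite{I}, and its limiting form as $\alpha\uparrow1$ holds in the plane. We do not settle the other cases. For $d=3$ and $\alpha\ge1/15$, our bounds for the maximal order are $2/\alpha$ and $(4-\alpha)/\alpha$.

The central step is a lemma that passes a disturbance from one vortex to the next \emph{in an unknown background strain}. It transmits the orientation of the disturbance with degree $-1$. A degree argument then prescribes the orientations in all cascades simultaneously, without computing their interactions. A counting argument that ignores their displacements gives the order.

Theorem \ref{thm:three} is independent of this construction. It comes from inserting one sign per eddy between the stages of Isett's scheme.

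\subsection{Outline}
Section \ref{sec:vortex} introduces driven vortices and cascades. The Main Lemma is stated in Section \ref{sec:ML} and proved in Section \ref{sec:proofML}. Section \ref{sec:thms} proves Theorems \ref{thm:main}--\ref{thm:plane}, and Section \ref{sec:higher} proves Theorems \ref{thm:scalar} and \ref{thm:three}.

\subsection{Notation}
We identify $\R^2$ with $\C$ and write $B_r=B(0,r)$, $\|\cdot\|_q=\|\cdot\|_{L^q}$ and $\|\cdot\|=\|\cdot\|_{C^1}$. A planar field $E$ is \emph{potential} if it is divergence and curl free, that is, if $\overline E$ is holomorphic. The Biot--Savart operator $K$ is given by $\overline{K\om}(x)=\frac1{2\pi i}\int\frac{\om(y)}{x-y}\,dy$. At points of distance at least $R$ from $\supp\om$,
\begin{equation}\label{far}
|\nb K\om|\le C\|\om\|_1R^{-2},\qquad\text{and}\quad
|\nb K\om|\le C\|\om\|_1\diam(\supp\om)R^{-3}\ \text{ if }\textstyle\int\om=0 .
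\end{equation}
Also $\|K\om\|_\infty\le C\|\om\|_1^{1/2}\|\om\|_\infty^{1/2}$.

All lower bounds for the order use the mass distribution principle. If an outer measure $\nu$ has $\nu(S)=1$ and $\nu(F)\le\exp(-(\diam F)^{-s})$ for all small sets $F$, then $\ord S\ge s$.

\section{Driven Vortices and Cascades}\label{sec:vortex}
\subsection{An unstable vortex}
For a radial function $G$ put
\[
U=KG,\qquad Lw=-U\cdot\nb w-Kw\cdot\nb G,\qquad Q(w)=\int y^2w(y)\,dy .
\]
We regard $L$ as an operator on $L^2(B_2)$. As in \cite{CFMS}, we obtain instability by smoothing a vortex with two jumps. We need in addition a single dominant mode.

\begin{lem}\label{lem:vortex}
There are a radial $G\in C_c^\infty(B_1)$ with $\int G=0$, a number $\la$ with $\re\la=1$, and functions $\eta\in C_c^\infty(B_1)$, $\zeta\in C_c^\infty(B_3)$ with angular dependence $e^{2i\theta}$ and $e^{-2i\theta}$, such that the following hold for $\ell(w)=\int\zeta w$.
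\begin{itemize}
\item[(a)] $L\eta=\la\eta$, $\ell\circ L=\la\ell$ and $\ell(\re(c\eta))=c$. For real $w$ and $\tau\ge0$,
\[\|e^{\tau L}w-\re(e^{\la\tau}\ell(w)\eta)\|_2\le Ce^{\tau/4}\|w\|_2 .\]
\item[(b)] For some $b_1,b_2\ne0$ we have $Q(\re(c\eta))=b_1\bar c$, and $\ell(-E\cdot\nb G)=b_2\overline E{}'(0)$ for every potential field $E$ on $B_1$.
\end{itemize}
\end{lem}

\begin{proof}
Take a smooth probability density $\chi$ supported in $[-1,1]$, and let $R_1=1/(2\sqrt3)$, $R_2=1/2$. Let $G$ vanish for large $r$, with
\[G'(r)=\sum_{j=1}^2\mu_j\,\epsilon^{-1}\chi\big((r-R_j)/\epsilon\big).\]
Here $\mu_1=-1$, and $\mu_2$ is chosen so that $\int r^2G'\,dr=0$, which means $\int G=0$. Then $U=h(r)y^\perp$ is supported in $B_1$. As $\epsilon\to0$ we have $\mu_2\to1/3$, while $h\to1/3$ on the inner layer and $h\to0$ on the outer layer.

The operator $L$ is a compact perturbation of the generator of a unitary group. So for each $\kappa>0$ its spectrum in $\{\re\ge\kappa\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{\tau L}=O(e^{\kappa\tau})$ on the complementary spectral subspace \cite[IV.2.12, V.3.1]{EN}. Since $L$ is real, commutes with rotations and annihilates radial functions, it suffices to study it on $g(r)e^{im\theta}$, $m\ge1$. There
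\[
Lg=-im\Big(hg-\frac{G'}r\psi_g\Big),\quad \psi_g(r)=-\frac1{2m}\int k_m(r,s)g(s)s\,ds,\quad k_m=\min\Big(\frac rs,\frac sr\Big)^m .
\]
Consider an eigenvalue $-imz$ with $z\notin\R$. Division by $h-z$ shows that its generalized eigenfunctions have the form $G'\xi/r$ with $\xi$ bounded. On such functions $L$ acts as $-im\mathcal R_m$, where
\[
\mathcal R_m\xi=h\xi+\frac1{2m}\int k_m(\cdot,s)\xi(s)G'(s)\,ds\qquad\text{on }L^2(|G'|dr).
\]

Suppose $\mathcal R_m\xi=z\xi$ with $z\notin\R$ and $\xi$ of norm one. Multiplying by $\bar\xi G'$, integrating and taking imaginary parts gives $\int|\xi|^2G'=0$. So each layer carries half of the squared norm. On one of them $|h-z|\ge1/8$, whereas $|(h-z)\xi|\le C/m$. Hence $m\le m_0$, with $m_0$ independent of small $\epsilon$.

For $m\le m_0$, rescale both layers to $[-1,1]$. As $\epsilon\to0$, $\mathcal R_m$ converges in operator norm on $L^2(\chi)^2$. The limit acts on pairs of mean zero functions by $\mathrm{diag}(1/3,0)$, and on pairs of constants by
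\[
\frac1{2m}\begin{pmatrix}2m/3-1&3^{-m/2-1}\\-3^{-m/2}&1/3\end{pmatrix}.
\]
The discriminant is a positive multiple of $(m-2)^2-3^{1-m}$, which is negative only for $m=2$. In that case the eigenvalue in the upper half plane is $z_0=\frac1{12}(1+i/\sqrt3)$, with eigenvector $(1,i\sqrt3)$. For small $\epsilon$, therefore, $\mathcal R_2$ has an algebraically simple eigenvalue $z\to z_0$. Put $\la=-2iz$. Apart from this mode and its conjugate, all eigenvalues of $L$ have real part at most $o(1)$. The eigenfunction $\xi$ can be normalized so that
\[
J:=\int r^2\xi G'\,dr\to\frac{-1+i\sqrt3}{12},\qquad\int\xi^2G'\,dr\to-2 .
\]

Let $g=G'\xi/r$ and $\eta=ge^{2i\theta}$. Extend $\xi$ to all $r$ by $\xi=\psi_g/(h-z)$. Elliptic regularity shows that $\eta$ and $\xi e^{-2i\theta}$ are smooth. Let $\zeta$ be a multiple of $\xi e^{-2i\theta}$, cut off radially outside $B_2$. The symmetry of $k_2$ gives $\ell\circ L=\la\ell$. Since $\int\xi^2G'\ne0$ we can arrange $\ell(\eta)=2$. Multiplying $G$ by a positive constant makes $\re\la=1$ and gives (a).

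Finally $Q(\re(c\eta))$ is a nonzero multiple of $\bar J\bar c$. If $\overline E=\sum e_ky^k$, then $E\cdot\nb G=G'\re\sum e_kr^ke^{i(k+1)\theta}$, so $\ell(E\cdot\nb G)$ is a nonzero multiple of $Je_1$.
\end{proof}

\subsection{Growth estimates}
\begin{defn}
A \textbf{driven vortex} is a smooth mean zero function $\Om=G+w$, compactly supported in a disk $B_R$ with $R\ge3$, that solves
\[\partial_\tau\Om+(K\Om+E)\cdot\nb\Om=0 .\]
Here $E(\tau,\cdot)$ is potential on $B_R$ and $E(\tau,0)=0$. The \textbf{strain} is $\mathsf e(\tau)=\sup_{B_R}|\nb E|$.
\end{defn}

The perturbation satisfies
\begin{equation}\label{weq}
\partial_\tau w=Lw-E\cdot\nb G-(Kw+E)\cdot\nb w .
\end{equation}
The $L^q$ norms of $\Om$ are conserved. Since $U$ is tangent to circles, particles obey
\begin{equation}\label{drift}
\Big|\frac d{d\tau}|y|\Big|\le\|Kw\|_\infty+\mathsf e|y| .
\end{equation}
The next lemma uses two norms, in the manner of \cite{BGS}.

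\begin{lem}\label{lem:growth}
There is $\ve_0>0$ such that, if $\supp\Om\subset B_2$ and $\|w\|+\mathsf e\le\ve_0$ on $[0,\tau]$, then
\begin{align}
\|w(\tau)-e^{\tau L}w(0)\|_2&\le C\int_0^\tau e^{\tau-s}(\mathsf e+\|w\|^2)\,ds,\label{duh}\\
\|w(\tau)\|&\le Ce^\tau\|w(0)\|+C\int_0^\tau e^{\tau-s}(\mathsf e+\|w\|^2)\,ds.\label{grow}
\end{align}
\end{lem}

\begin{proof}
The first bound is Duhamel's formula for \eqref{weq}. For the second, write
\[\partial_\tau w+(U+Kw+E)\cdot\nb w=-(Kw+E)\cdot\nb G .\]
The derivative of the flow of $U$ grows at most linearly, so it is bounded by $\frac12e^{T_0/4}$ over some fixed time $T_0$. For small $\ve_0$, the perturbed flow and its inverse have derivative at most $e^{T_0/4}$ along any trajectory segment of that duration in $\overline B_2$. Hence the bound is $Ce^{s/4}$ along segments of duration $s$. Since $w$ vanishes outside $B_2$, integration along trajectories gives
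\[
\|w(\tau)\|\le Ce^{\tau/4}\|w(0)\|+C\int_0^\tau e^{(\tau-s)/4}\big(\|Kw\|_{C^1(B_2)}+\mathsf e\big)\,ds .
\]
For any $\delta>0$ we have $\|Kw\|_{C^1(B_2)}\le C\|w\|_{C^{1/2}}\le\delta\|w\|+C_\delta\|w\|_2$. Gronwall's inequality absorbs $\delta\|w\|$ at the cost of replacing $1/4$ by $1/2$. Now bound $\|w\|_2$ by \eqref{duh} and Lemma \ref{lem:vortex}(a).
\end{proof}

\subsection{The transfer map}
\begin{prop}\label{prop:depart}
For each $c\in\C$ there is an Euler flow on $\R\times\R^2$ with bounded, compactly supported vorticity $W_c(\tau)$ and the following property. Let $\Om^j=G+w^j$ be driven vortices on $[\tau_j,\tau_j']$, where $\tau_j\to-\infty$ and $\tau_j'\to\infty$. Suppose that for some $M\ge1$
\[
\supp\Om^j(\tau_j)\subset\overline B_{3/2},\quad \|w^j(\tau_j)\|\le Me^{\tau_j},\quad e^{-\la\tau_j}\ell(w^j(\tau_j))\to c,\quad \sup\mathsf e^j=o(e^{\tau_j}).
\]
Then $\Om^j(\tau)\rightharpoonup W_c(\tau)$ for every $\tau$. Moreover there is $\tau_M$ such that, for large $j$,
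\begin{equation}\label{early}
\supp\Om^j\subset B_2,\qquad\|w^j(\tau)\|\le CMe^\tau\qquad(\tau_j\le\tau\le-\tau_M).
\end{equation}
\end{prop}

\begin{proof}
While Lemma \ref{lem:growth} applies, \eqref{grow} gives
\[\|w^j(\tau)\|\le C(M+o(1))e^\tau+C\int_{\tau_j}^\tau e^{\tau-s}\|w^j\|^2ds.\]
A continuity argument, with \eqref{drift} for the support, proves \eqref{early} when $Me^{-\tau_M}$ is small. By \eqref{drift} the supports stay bounded on compact time intervals. The $\Om^j$ are uniformly bounded and weakly equicontinuous in time. So a subsequence converges weakly at every time, with locally uniform convergence of the velocities, to an Euler flow $W$. By \eqref{duh} and Lemma \ref{lem:vortex}(a), as $\tau\to-\infty$,
\begin{equation}\label{asym}
\supp W\subset\overline B_2,\quad\|W-G\|_{\rm Lip}=O(e^\tau),\quad\|W-G-\re(ce^{\la\tau}\eta)\|_2=O(e^{2\tau}).
\end{equation}
Such sequences exist: take $E=0$ and $w^j(\tau_j)=\re(ce^{\la\tau_j}\eta)$. It remains to show that \eqref{asym} determines $W$.

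Let $Y=W-W'$ be the difference of two distinct such flows. By Yudovich's theorem \cite{Y}, $Y(\tau)\ne0$ for all $\tau$. From $\partial_\tau Y+KW\cdot\nb Y=-KY\cdot\nb W'$ we get, for very negative $\tau$,
\begin{equation}\label{Yest}
\|Y(\tau)\|_2\le C\int_{-\infty}^\tau\|KY\|_{L^2(B_2)}\,ds .
\end{equation}
Since $e^{-3\tau/2}\|Y(\tau)\|_2\to0$ at $-\infty$, this function attains its maximum over $(-\infty,-k]$ at some time $t_k$. Then $Y_k=Y(\cdot+t_k)/\|Y(t_k)\|_2$ satisfies $\|Y_k(\tau)\|_2\le e^{3\tau/2}$ for $\tau\le0$. A subsequence converges weakly at each time to a solution of $\partial_\tau Y_\infty=LY_\infty$ with the same bound. Thus $\|Y_\infty(\tau)\|_2\le Ce^{\tau-s}e^{3s/2}$ for all $s<\tau$, and $Y_\infty=0$. As $K$ is compact, \eqref{Yest} and dominated convergence give $1=\|Y_k(0)\|_2\to0$, a contradiction.
\end{proof}

We have $Q(W_1(\tau))=b_1e^{\bar\la\tau}+O(e^{2\tau})$ at $-\infty$. At $+\infty$ we have $Q(W_1(\tau))=O(\tau^2)$, since the support grows at most linearly. Hence $\int_\R e^{-z\tau}Q(W_1(\tau))\,d\tau$ is holomorphic in $0<\re z<1$. It is not identically zero, by injectivity of the Fourier transform. Fix $a\in[100,101]$ so that it does not vanish at $z=\la/a$, and define
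\[
\cT(c)=-\frac{3b_2}{2\pi i}\int_\R e^{-\la\tau/a}Q(W_c(\tau))\,d\tau .
\]
For $c=e^{\la s+i\theta}$ with $s,\theta$ real, uniqueness gives $W_c(\tau,y)=W_1(\tau+s,e^{i\theta/2}y)$. Consequently
\[\cT(e^{\la s+i\theta})=e^{\la s/a-i\theta}\,\cT(1).\]
So $\cT$ maps $\C\setminus\{0\}$ to itself with degree $-1$, and $|\cT(c)|=|c|^{1/a}|\cT(1)|$. With $c_*=|\cT(1)|^{a/(a-1)}$, it maps the annulus $\A=\{c_*/2\le|c|\le2c_*\}$ into its interior.

\subsection{Cascades}
The amplitudes, positions, radii and times are
\[
A_m=a^m,\qquad d_m=((m-1)!)^{-3},\qquad r_m=\frac{d_m}m,\qquad s_m=(6+10a)\sum_{k>m}\frac{\log k}{A_k}.
\]
For large $m$ we have $A_ms_m\le11\log m$.

\begin{defn}\label{def:cascade}
Let $n_0<N$. A \textbf{cascade} consists of smooth functions $\om_m$, $n_0\le m\le N$, on $[s_N,s_{n_0}]\times\R^2$, each transported by
\[u=u^b+\sum_mK\om_m .\]
Put $u_m=u-K\om_m$. Define the centers $z_m$ and the profiles $\Om_m=G+w_m$ by
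\[
\dot z_m=u_m(t,z_m),\quad z_m(s_N)=d_m,\qquad \om_m(t,x)=A_m\Om_m\Big(t,\frac{x-z_m(t)}{r_m}\Big).
\]
We require the following.
\begin{itemize}
\item At $t=s_N$, $w_m=0$ for $m<N$, and $w_N=\re(N^{-6\la}\gamma\eta)$ for a \textbf{seed} $\gamma$ with $|\gamma|=c_*$.
\item All supports lie in $B(z_{n_0},1/10)$.
\item The background $u^b$ is potential on $B(z_{n_0},1)$, and $|\nb u^b|\le A_{n_0}n_0^{-20}$ there.
\end{itemize}
\end{defn}

Nothing else is assumed of $u^b$; it may depend on the seed. For large $n_0$, at all times and for all $m$,
\begin{equation}\label{apriori}
\textstyle\int\om_m=0,\quad\|\om_m\|_1\le CA_mr_m^2,\quad\|K\om_m\|_\infty\le CA_mr_m,\quad|\nb u^b|\le A_mm^{-20}.
\end{equation}

\section{The Main Lemma}\label{sec:ML}
Call a cascade \textbf{$M$-prepared at level $n$} if
\[
\supp\Om_n\subset\overline B_{3/2}\ \text{ and }\ \|w_n\|\le Mn^{-6}\ \text{ on }[s_N,s_n],\qquad c_n:=n^{6\la}\ell(w_n(s_n))\in\A .
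\]

\begin{lem}[Main Lemma]\label{lem:main}
There is $M\ge1+c_*\|\eta\|$ such that the following holds for all sufficiently large $n_0$. A cascade that is $M$-prepared at a level $n>n_0$ is $M$-prepared at level $n-1$, and
\begin{equation}\label{transfer}
\big|c_{n-1}-n^{16(\la-1)}\cT(c_n)\big|\le c_*/4 .
\end{equation}
\end{lem}

The factor $n^{16(\la-1)}$ has modulus one. Every cascade is prepared at level $N$, with $c_N=\gamma$. It is therefore prepared at every level.

\section{Proof of the Main Lemma}\label{sec:proofML}
We work on $[s_N,s_{n-1}]$, an interval of length at most $CA_n^{-1}\log n$. Constants $C$ do not depend on $M$, which is fixed at the end. It suffices to prove the conclusion for all late terms of a sequence of cascades with $n_0\to\infty$ and $c_n\to c\in\A$. The symbol $o(1)$ refers to this sequence.

\subsection{Positions of the vortices}
A \emph{marked point of index $m$} is either $z_m$ or a fluid particle in $\supp\om_m$.

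\begin{lem}\label{lem:pos}
For $m\le n+1$, the vector joining two marked points of indices at least $m$ changes by at most $Cd_mn^{-1}\log n$.
\end{lem}

\begin{proof}
Suppose that up to some time these changes are at most $d_m/100$ for all $m\le n+1$. Then for $j\le n+1$ the marked points of index $j$ lie in $B(z_j,d_j/10)$, and those of larger index lie in $B(z_j-d_j,d_j/10)$. The convex hull of the points of index at least $m$ has diameter at most $3d_m$. On it, $|\nb K\om_j|\le CA_jj^{-2}$ for $j<m$, by \eqref{far}. The relative speed of two such points is therefore at most
\[
C\sum_{j\ge m}A_jr_j+Cd_m\Big(A_mm^{-20}+\sum_{j<m}A_jj^{-2}\Big)\le Cd_m\frac{A_m}m\le Cd_m\frac{A_n}n .
\]
Integration gives the stated bound, which improves on $d_m/100$.
\end{proof}

For $m\le n$ let $\cB_m=B(z_m,d_m/4)$. This disk contains $\supp\om_m$. Its distance from the marked points of index $j\neq m$ is at least $\frac12d_{\min(j,m)}$. Thus $\Om_m$ is a driven vortex in the time variable $A_mt$, with
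\begin{equation}\label{crude}
E(y)=\frac{u_m(z_m+r_my)-u_m(z_m)}{A_mr_m},\qquad \mathsf e_m=A_m^{-1}\sup_{\cB_m}|\nb u_m|\le Cm^{-2}.
\end{equation}

\subsection{Estimating the interactions}
We use the time $\tau=A_n(t-s_n)-6\log n$. The times $s_N$, $s_n$, $s_{n-1}$ become
\[\tau_0\in[-17\log n,-6\log n],\qquad\tau_1=-6\log n,\qquad\tau_2=10a\log n .\]
Put $X=\max_{m<n}\|w_m\|$, so that $X(\tau_0)=0$. Let $\tau_*\le\tau_2$ be maximal with $X\le n^{-5}$ on $[\tau_0,\tau_*]$. By \eqref{drift} and \eqref{crude}, the supports of the $\Om_m$ with $m<n$ expand by at most $Cn^{-2}\log n$ on this interval, and so remain in $B_{3/2}$.

On $[\tau_0,\tau_*]$ we list the contributions to $A_n^{-1}\nb u_m$ on $\cB_m$, for $m\le n$. Recall that $KG$ vanishes outside $B_1$.
\begin{itemize}
\item[(i)] The background and the vortices $j<n$, $j\ne m$, contribute at most
\[n^{-20}+CA_n^{-1}\sum_{j<n}A_jj^{-2}X\le n^{-20}+Cn^{-2}X .\]
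\item[(ii)] By \eqref{far}, the vortices $j>n$ contribute at most $Cr_{n+1}^2d_n^{-2}\le Cn^{-8}$ if $m=n$. If $m<n$ they contribute at most $Cr_{n+1}^2d_{n+1}d_{n-1}^{-3}\le Cn^{-20}$.
\item[(iii)] Let $m<n$, $x\in\cB_m$ and $\xi=(x-z_n)/r_n$. Then $|\xi|\ge n^4/3$, while $|y|\le C\log n$ on $\supp w_n$ by Lemma \ref{lem:pos}. Expanding the kernel, vortex $n$ contributes
\begin{equation}\label{multipole}
A_n^{-1}\big(\overline{K\om_n}\big)'(x)=-\frac1{2\pi i}\Big(\frac{2P}{\xi^3}+\frac{3Q}{\xi^4}\Big)+O(n^{-20}I),
\end{equation}
where $P=\int yw_n$, $Q=Q(w_n)$ and $I=\int(1+|y|^3)|w_n|$.
\end{itemize}
Set $F=n^{-20}(1+I)+n^{-12}|P|+n^{-16}|Q|$. Apply \eqref{grow} to each $\Om_m$, $m<n$, in its own time variable. Since $A_m\le A_n/a$,
\[X(\tau)\le C\int_{\tau_0}^\tau e^{(\tau-s)/a}(F+n^{-2}X)\,ds .\]
The interval has length $O(\log n)$, so Gronwall's inequality yields
\begin{equation}\label{X}
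X(\tau)\le C\int_{\tau_0}^\tau e^{(\tau-s)/a}F(s)\,ds\qquad(\tau\le\tau_*).
\end{equation}

\subsection{The signal emitted by the $n$-th vortex}
The crude bound $I\le C\log^3n$ gives $F\le n^{-11}$. By \eqref{X}, $X\le Cn^{-11+18/a}$ for $\tau\le\min(\tau_*,\log n)$. Hence $\tau_*\ge\log n$.

By (i) and (ii), $\mathsf e_n\le Cn^{-7}=o(e^{\tau_1})$ on $[\tau_0,\tau_*]$. Preparedness supplies the other hypotheses of Proposition \ref{prop:depart} for $\Om_n$ on $[\tau_1,\tau_*]$. Therefore $Q(\tau)\to Q(W_c(\tau))$ for each $\tau$.

We claim that
\begin{equation}\label{envelope}
I(\tau)\le C_M\phi(\tau)\ \text{ on }[\tau_0,\tau_*],\qquad
\phi(\tau)=\begin{cases}e^{\tau/3},&\tau\le0,\\(1+\tau)^3,&\tau\ge0.\end{cases}
\end{equation}
On $[\tau_0,\tau_1]$ this follows from preparedness, since $e^{\tau_0/3}\ge n^{-6}$. On $[\tau_1,-\tau_M]$ it follows from \eqref{early}. Afterwards $\|w_n\|_1\le C$, and the support has radius at most $C_M(1+|\tau|)$ by \eqref{drift}.

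The dipole $P$ vanishes at $\tau_0$. We have $\int\Om_nK\Om_n=0$ by antisymmetry of the kernel, and $\int EG=0$ by the mean value property. Hence $dP/d\tau=\int Ew_n$, and $|P|\le C_Mn^{-7}(\log n)\phi$. It follows that
\begin{equation}\label{F}
F\le n^{-16}|Q|+n^{-20}+C_Mn^{-18}\phi .
\end{equation}

\subsection{Verifying the conclusions of the Main Lemma}
The function $e^{-s/a}\phi(s)$ is integrable on $\R$, and $\int_{\tau_0}^\infty e^{-s/a}ds\le an^{17/a}$. By \eqref{envelope}, \eqref{F} and dominated convergence,
\[
n^{16}\int_{\tau_0}^{\tau_*}e^{-s/a}F\,ds\le\int_\R e^{-s/a}|Q(W_c(s))|\,ds+o(1).
\]
The integral on the right is a constant multiple of $|c|^{1/a}$. So for late terms of the sequence \eqref{X} gives
\begin{equation}\label{Xfinal}
X(\tau)\le C_1n^{-16}e^{\tau/a}\le C_1n^{-6},
\end{equation}
with $C_1$ independent of $M$. In particular $\tau_*=\tau_2$. We fix $M=\max(C_1,1+c_*\|\eta\|)$. This gives the support and norm bounds at level $n-1$.

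It remains to compute $c_{n-1}$. Let $f=\ell(w_{n-1})$. At $x=z_{n-1}$, Lemma \ref{lem:pos} gives $\xi=(1+o(1))n^4$. Apply $\ell$ to \eqref{weq} and use Lemma \ref{lem:vortex} and (i)--(iii). The last term of \eqref{weq} contributes $O(n^{-2}X)$ by \eqref{crude}. We find
\[
\frac{df}{d\tau}=\frac\la af-\frac{3b_2}{2\pi i}(1+o(1))n^{-16}Q+O\big(n^{-20}+C_Mn^{-18}\phi+n^{-2}X\big),\qquad f(\tau_0)=0 .
\]
By \eqref{Xfinal}, the integral of the error against $e^{-\tau/a}$ is $o(n^{-16})$. Dominated convergence gives $f(\tau_2)=n^{10\la-16}(\cT(c)+o(1))$. Hence
\[c_{n-1}=n^{16(\la-1)}\cT(c_n)+o(1).\]
This proves \eqref{transfer}. It also gives $c_{n-1}\in\A$, because $\cT(\A)$ lies in the interior of $\A$. \qed

\section{Proof of the Main Theorems}\label{sec:thms}
\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\delta=\ve^{1/\alpha}$, and let $v_\delta$ be a spatial mollification of $v\in\cS$ at scale $\delta$. Then $\|v-v_\delta\|_\infty\le C\ve$ and $\|\nb v_\delta\|_\infty\le C\delta^{\alpha-1}$. By the commutator estimate of \cite{CET}, $v_\delta$ solves \eqref{euler} with a force bounded by $C\delta^{2\alpha-1}$. For $v,v'\in\cS$ the energy estimate gives
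\[\frac d{dt}\|v_\delta-v'_\delta\|_2\le C\delta^{\alpha-1}\big(\|v_\delta-v'_\delta\|_2+\ve\big).\]
So two solutions that are $\ve$-close at the times in $\delta^{1-\alpha}\Z\cap[0,T]$ are $C\ve$-close on $[0,T]$. There are at most $C\delta^{\alpha-1}$ such times. At each of them the entropy is at most $C\ve^{-d/\alpha}$, which is the bound for a ball of $C^\alpha(\T^d)$ in the uniform norm \cite{KT}. Multiplying gives the result.
\end{proof}

Consider planar solutions with a fixed mean and with vorticity bounded in $L^\infty_tL^q_x$ for every $q<\infty$. Then $\nb v$ and $\partial_tv$ are bounded in the same spaces, so $v$ is bounded in $C^\alpha_{t,x}$ for every $\alpha<1$. Under locally uniform convergence the mean zero pressures converge in $L^2_{\rm loc}$, so \eqref{euler} and the local energy equality pass to the limit. Letting $\alpha\uparrow1$ in Theorem \ref{thm:upper} now proves the first half of Theorem \ref{thm:plane}.

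\subsection{Arrays of cascades}
Let $v^s\in\mathcal X$ be smooth, with vorticity $\om^s$ vanishing on some small disk $B(x_*,4l_0)$. Such fields are dense in $\mathcal X$: cut off the vorticity of a smooth field near a point, and restore its mean with a bump elsewhere.

In $B(x_*,l_0)$ choose squares of sides $l_k=l_1k^{-2}$, $k\ge1$, the $k$-th at distance at least $l_k$ from all the others. Divide the $k$-th into $4^k$ equal squares, with centers $x_i$, $i\in I_k$, and put $\rho_i=2^{-k}l_k/10$. Then
\begin{equation}\label{sum}
|x_i-x_j|\ge10\rho_i\quad(j\ne i),\qquad\sup_i\sum_{j\ne i}\frac{\rho_j^3}{|x_i-x_j|^3}\le C .
\end{equation}
Indeed, the generation of $i$ contributes a convergent lattice sum, and any other generation $k$ contributes at most $2^{-k}$. Let $v_0$ have the mean of $v^s$ and the vorticity
\begin{equation}\label{data}
\om^s+\sum_i\sum_{m\ge n_0}A_mG\Big(\frac{x-x_i-\rho_id_m}{\rho_ir_m}\Big).
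\end{equation}
The supports are disjoint, $\sum\rho_i^2<\infty$, and $\sum A_m^qr_m^2<\infty$ for every $q$. So $v_0\in\mathcal X$, and $v_0\to v^s$ in $\mathcal X$ as $n_0\to\infty$. We show that $v_0$ has the properties in Theorem \ref{thm:plane} when $n_0$ is large.

Let $N>n_0$, and choose seeds $\gamma=(\gamma_i)$ of modulus $c_*$ for $i\in I_1\cup\dots\cup I_N$. In \eqref{data} keep only these $i$ and only $m\le N$. In the terms with $m=N$ replace $G$ by $G+\re(N^{-6\la}\gamma_i\eta)$. Let $v^{N,\gamma}$ be the global smooth solution with this vorticity at time $s_N$ and the mean of $v^s$. Denote the transported summands by $\om^i_m$, and put $\om^i=\sum_m\om^i_m$. Let $y_i(t)$ be the center of $\om^i_{n_0}$, defined as in Definition \ref{def:cascade}.

\begin{lem}\label{lem:array}
Let $n_0$ be large. For all $N$, $\gamma$ and $i$, the functions $\om^i_m(t,x_i+\rho_i\,\cdot)$ form a cascade. Also $\frac12\le|y_i-y_j|/|x_i-x_j|\le2$ on $[s_N,s_{n_0}]$.
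\end{lem}

\begin{proof}
Constants here may depend on $v^s$ and $l_0$, but not on $n_0$, $N$, $\gamma$. The velocity is bounded and $s_{n_0}$ is small. So the arrays stay in $B(x_*,2l_0)$, and the transported $\om^s$ stays outside $B(x_*,3l_0)$. The latter induces a uniformly Lipschitz field on the smaller disk. Near the origin, the periodic Biot--Savart kernel differs from the planar one by a smooth function.

Suppose that up to some time the distance bounds hold and $\supp\om^j\subset B(y_j,\rho_j/10)$ for all $j$. The field induced by $\om^j$ is bounded by $C\rho_j$. For $|x-y_j|\ge\rho_j$ its gradient is at most $C\rho_j^3|x-y_j|^{-3}$. By \eqref{sum}, the field $v^{N,\gamma}-K\om^i$, which is potential on $B(y_i,\rho_i)$, has gradient at most $C$ there. So the particles of $\om^i$ move relative to $y_i$ with speed at most $C\rho_i$.

For a third index $j'$, join $y_i$ to $y_j$ by a path of length at most $\pi|y_i-y_j|$ that comes no closer to $y_{j'}$ than its nearer endpoint. Integrating the gradient bound for $\om^{j'}$ along this path, and summing with \eqref{sum}, gives $|\dot y_i-\dot y_j|\le C|x_i-x_j|$.

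Since $s_{n_0}\to0$, the assumed bounds improve and hold throughout. Finally, the rescaling leaves velocity gradients unchanged, and $C\le A_{n_0}n_0^{-20}$ for large $n_0$.
\end{proof}

\subsection{Prescribing the phases}
As $N\to\infty$ we have $s_N\to0$, and $v^{N,\gamma}(s_N)\to v_0$ in $\mathcal X$ uniformly in $\gamma$. So the locally uniform limit points of the $v^{N,\gamma}$ form a compact set $\cS'\subset\cS(v_0)$.

Fix $n\ge n_0$ and take $N>n$. By the Main Lemma, cascade $i$ has a coefficient $c^i_n\in\A$, which depends continuously on all the seeds. The segment between the two numbers compared in \eqref{transfer} avoids zero. By induction, $\gamma\mapsto c^i_n$ is therefore homotopic in $\C\setminus\{0\}$ to $\gamma\mapsto\gamma_i^{\pm1}$. Hence
\begin{equation}\label{degree}
(\gamma_i)_i\longmapsto\big(c^i_n/|c^i_n|\big)_i\quad\text{is a map of tori of degree }\pm1 .
\end{equation}
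The same is true for any subset of the indices, with the other seeds frozen. In particular the map is onto.

We express $c^i_n$ through the velocity alone. Let $\chi_i$ be a smooth radial probability density supported in $\{2\rho_ir_n<|x|<3\rho_ir_n\}$. For $v\in C([0,s_n];L^2)$ solve
\[\dot Z_i=(v*\chi_i)(t,Z_i),\qquad Z_i(0)=x_i+\rho_id_n,\]
and put
\[\Gamma_i(v)=n^{6\la}A_n^{-1}\int\curl v\big(s_n,Z_i(s_n)+\rho_ir_ny\big)\zeta(y)\,dy .\]
Both $Z_i$ and $\Gamma_i$ are locally Lipschitz in $v$. The field $K\om^i_n$ has mean zero on circles that enclose $\supp\om^i_n$, and the remaining velocity is harmonic on the disks in question. So for $v=v^{N,\gamma}$ the center of $\om^i_n$ solves the same equation as $Z_i$ on $[s_N,s_n]$. Since $s_N\to0$ and $\int\zeta G=0$, we get $\Gamma_i(v^{N,\gamma})-c^i_n\to0$ uniformly in $\gamma$, for each $i$.

By \eqref{degree} and compactness, for every sequence $\beta=(\beta_i)$ of unit complex numbers we can choose $v_\beta\in\cS'$ with
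\[\Gamma_i(v_\beta)/|\Gamma_i(v_\beta)|=\beta_i\qquad\text{for all }i .\]

We can now treat the covering dimension. Given $T$, take $s_n\le T$ and view $\cS'$ in $C([0,T];L^2)$. Choose $k$ indices. Then $\Phi=(\Gamma_i/|\Gamma_i|)$ maps a neighborhood of $\cS'$ to the $k$-torus. Let $\pi$ be a map of degree one from this torus to the sphere $S^k$.

If $\dim\cS'<k$, every map $\cS'\to S^k$ is null-homotopic \cite[Chapter VI]{HW}. Since $S^k$ is an absolute neighborhood retract, $\pi\circ\Phi$ is then null-homotopic on a neighborhood of $\cS'$. For large $N$ this neighborhood contains every $v^{N,\gamma}$, which contradicts \eqref{degree}. So $\cS'$, and with it $\cS(v_0)$, has infinite covering dimension.

\subsection{Counting the states at a fixed time}
Let $\mathbb P^*$ be the outer measure for independent uniform phases $\beta_i$. Fix a generation $k$, and write $\rho$ for the common value of $\rho_i$, $i\in I_k$. Put
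\[\varrho=\rho r_n,\qquad\sigma=n^{-6},\qquad f_\beta=A_n^{-1}\curl v_\beta(s_n),\]
and let $Z_i$ now denote the position at time $s_n$ for $v_\beta$. The following properties pass to $v_\beta$ from the approximations.
\begin{itemize}
\item[(P1)] Distinct points $Z_i$, $i\in I_k$, are at least $4\rho$ apart. Those coming from adjacent squares are at most $21\rho$ apart.
\item[(P2)] On $B_8$ we have $f_\beta(Z_i+\varrho y)=G(y)+w_i(y)$, where $\|w_i\|_\infty\le M\sigma$. Also $|\ell(w_i)|\ge c_*\sigma/2$, and $n^{6\la}\ell(w_i)$ has direction $\beta_i$.
\item[(P3)] If $3\varrho\le|x-Z_i|\le\rho$, then $|\int G(y)f_\beta(x+\varrho y)\,dy|\le Cn^{-3}$.
\end{itemize}
The first two follow from Lemmas \ref{lem:pos} and \ref{lem:array} and from preparedness. In (P3) only cascade $i$ matters, and its vortex $n$ misses the support of the test function. Its vortices $m<n$ are prepared, so their contribution to $f_\beta$ has Lipschitz constant $O(n^{-3})$ in $y$; recall that $\int G=0$. Its vortices $m>n$ have total mass $O(n^{-6})$ in $y$.

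\begin{lem}\label{lem:count}
Let $n_0$ be large. There is $c>0$, depending on $n$, such that the following holds for all large $k$. If $\{v_\beta(s_n):\beta\in\mathcal E\}$ has $L^2$ diameter at most $c\,2^k\rho^2$, then $\mathbb P^*(\mathcal E)\le\exp(-4^k)$.
\end{lem}

\begin{proof}
Constants $C$ are independent of $n$ and $k$. Fix $\beta^0\in\mathcal E$. Call $i\in I_k$ \emph{good} for $\beta\in\mathcal E$ if
\[\|v_\beta(s_n)-v_{\beta^0}(s_n)\|_{L^2(B(Z_i,2\rho))}\le2c\rho^2 .\]
These disks are disjoint, so at least half of the indices are good.

Partition $\T^2$ into equal square cells of diameter between $\rho/2$ and $\rho$. The \emph{code} of $\beta$ consists of its set of good indices and the list of cells containing the $Z_i$. Order $I_k$ along a path through adjacent squares. By (P1), each cell of the list leaves boundedly many choices for the next. So there are at most $C\rho^{-2}C^{4^k}$ codes.

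Let $\beta,\beta'$ have the same code, and let $i$ be good. Then $|Z_i-Z_i'|\le\rho$, and the two velocities differ by at most $4c\rho^2$ in $L^2(B(Z_i,\rho))$. For small $c$ this gives
\begin{equation}\label{close}
\|(f_\beta-f_{\beta'})(Z_i+\varrho\,\cdot)\|_{H^{-1}(B_5)}\le\sigma^2 .
\end{equation}
Put $\xi=(Z_i-Z_i')/\varrho$. Test \eqref{close} with $G$, using (P2) for $\beta$ and (P3) for $\beta'$. This forces $|\xi|<3$. By (P2), the function in \eqref{close} is then $G+w_i-(G+w_i')(\cdot+\xi)$.

For $|\xi|\le3$ we have $\|G-G(\cdot+\xi)\|_{H^{-1}(B_5)}\ge|\xi|/C$. Hence $|\xi|\le C\sigma$. Now test with $\zeta$. Its angular dependence gives $\int\zeta G=0$ and $\int\zeta\nb G=0$, so $|\ell(w_i)-\ell(w_i')|\le C\sigma^2$. By (P2), $|\beta_i-\beta_i'|\le C\sigma$.

Thus a code confines at least $4^k/2$ phases to arcs of length $C\sigma$, and
\[\mathbb P^*(\mathcal E)\le C\rho^{-2}\,C^{4^k}(C\sigma)^{4^k/2}.\]
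This is at most $\exp(-4^k)$ when $n_0$ and $k$ are large.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:plane} and \ref{thm:main}]
The threshold in Lemma \ref{lem:count} is a constant times $k^{-4}2^{-k}$. So $\nu(F)=\mathbb P^*\{\beta:v_\beta(s_n)\in F\}$ satisfies the hypothesis of the mass distribution principle for every $s<2$. The states at time $s_n$ therefore have order at least $2$. Evaluation at $s_n\le T$ is Lipschitz, so $\cS(v_0)$ has order at least $2$ as well. The upper bound gives equality in both cases, and Theorem \ref{thm:plane} is proved.

The map $v\mapsto(v(t,x_1,x_2),0,\dots,0)$ is an isometry into flows on $\T^d$, and it preserves the local energy equality. This proves Theorem \ref{thm:main}.
\end{proof}

\section{Extensions to Higher Dimensions}\label{sec:higher}
\subsection{A passive third component}
\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Take $n=n_0$. For each approximation put
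\[\Theta^{N,\gamma}=A_n^{-1}\sum_i\rho_i^\alpha\,\om^i_n\qquad\text{on }[s_N,s_n].\]
This scalar is transported by $v^{N,\gamma}$, so $(v^{N,\gamma},\Theta^{N,\gamma},0,\dots,0)$ is a smooth Euler flow on $\T^d$.

By preparedness, the $i$-th summand has size $O(\rho_i^\alpha)$ and spatial gradient $O(\rho_i^{\alpha-1})$. The transport equation gives the same bound for its time derivative. The supports are disjoint, so the sum is bounded in $C^\alpha_{t,x}$.

Along a subsequence of the approximations defining $v_\beta$, we obtain a limit $(v_\beta,\Theta_\beta,0,\dots,0)$ on $[0,s_n]$. It satisfies \eqref{euler} and the local energy equality, and its initial value does not depend on $\beta$.

Properties (P1)--(P3) hold for $f_\beta=\rho^{-\alpha}\Theta_\beta(s_n)$. The proof of Lemma \ref{lem:count} applies with $\Theta_\beta$ in place of $v_\beta$ and $\rho^{1+\alpha}$ in place of $\rho^2$, since \eqref{close} then holds even in $L^2$. The threshold becomes a constant times $k^{-2-2\alpha}2^{-\alpha k}$, so the states at time $s_n$ have order at least $2/\alpha$. The reverse inequality follows from the entropy bound for $C^\alpha(\T^2)$ \cite{KT}. Finally, the symmetry $v\mapsto s_nv(s_nt,x)$ changes the time interval to $[0,1]$.
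\end{proof}

\subsection{The optimal size in three dimensions}
Notation in this subsection is independent of the preceding sections. By a \emph{flow} we mean a dissipative Euler--Reynolds flow of \cite{I} on $\R\times\T^3$. This is a solution of
\begin{equation}\label{ER}
\begin{gathered}
\partial_tv+\dv(v\otimes v)+\nb p=\dv R,\qquad\dv v=0,\\
\cD[v,p]=D_t\kappa+\dv(Rv)+\dv\varphi-\mu,
\end{gathered}
\end{equation}
with $R$ symmetric, $\mu\ge0$ and $D_t=\partial_t+v\cdot\nb$. Given $\Xi\ge2$ and $E>0$, put $\tau=(\Xi E^{1/2})^{-1}$. The flow has \emph{size} $(\Xi,E)$ if
\begin{gather*}
\|\nb^jv\|_\infty\le\Xi^jE^{1/2},\qquad\|\nb^jp\|_\infty\le\Xi^jE\qquad(j=1,2),\\
\|\nb^jF\|_\infty\le\Xi^jE\quad(j\le2),\qquad\|\nb^jD_tF\|_\infty,\ \|\nb^jD_tp\|_\infty\le\tau^{-1}\Xi^jE\quad(j\le1)
\end{gather*}
for $F=R,\kappa,E^{-1/2}\varphi$. It \emph{ends by} $t_1\le\infty$ if $v,R,\kappa,\varphi$ vanish for $t>t_1$. We use finitely many stages of Isett's scheme, in the following form.

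\begin{prop}[Isett]\label{prop:isett}
For $\alpha'<1/15$ there is $C_0$ with the following property. Let $\Lambda\ge1$. To each flow of size $(\Xi,E)$ that ends by $t_1$ one can assign a flow of size $(\Lambda\Xi,C_0\Lambda^{-2\alpha'}E)$ that ends by $t_1+C_0\tau$, in such a way that:
\begin{itemize}
\item[(a)] the velocity increment $V$ satisfies $\|V\|_\infty\le C_0E^{1/2}$, and $|\int\phi\cdot V(t)|\le C_0\Xi^{-1}E^{1/2}\|\nb\phi\|_1$ for all $t$ and all smooth $\phi$;
\item[(b)] the increment of $\mu$ is nonnegative, depends only on $(\Xi,E,\Lambda,t_1)$, and is zero if $t_1=\infty$;
\item[(c)] flows that agree for $t\le t_0$ are assigned flows that agree for $t\le t_0-C_0\tau$.
\end{itemize}
\end{prop}

\begin{proof}
Our size condition is the bound $(\Xi,E,E,E,E)$ on the compound frequency energy levels of order $2$ in \cite{I}. Apply \cite[Lemma 6.1]{I}, and then iterate \cite[Lemma 3.1]{I} as in the proof of \cite[Theorem 7]{I}, always taking the first of the two outputs.

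Section 6 of that paper shows the following, with constants depending only on $\alpha'$. The ratios $\Xi_{(k+1)}/\Xi_{(k)}$ are bounded. The amplitudes and time scales decrease geometrically. All energy levels at stage $k$ are at most $C(\Xi_{(k)}/\Xi)^{-2\alpha'}E$.

Stop at the last $k$ with $\Xi_{(k)}\le\Lambda\Xi$. The support bound and (a)--(c) are stated for a single stage in \cite[Lemma 3.1]{I}, and the estimates sum as geometric series.
\end{proof}

We now add one free sign per eddy. Fix a smooth symmetric tensor $S(s,y)$ supported in $\{|s|<1/10,\ |y|<1/5\}$, with $\dv\dv S=0$ and $\dv S(0,\cdot)\not\equiv0$. The symmetric gradient of a suitable divergence free field will do.

Consider a flow of size $(\Xi,E)$, with $\Xi$ an integer and $\tau$ small. For $t_0\in\tau\Z\cap[\frac58,\frac78]$ and $x_0\in\Xi^{-1}\Z^3/\Z^3$ put
\[
w_{t_0,x_0}=E^{1/2}(\dv S)\Big(\frac{t-t_0}\tau,\ \Xi\big(x-x_0-(t-t_0)v(t_0,x_0)\big)\Big).
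\]
The bound on $\nb v$ shows that these fields have disjoint supports.

\begin{lem}\label{lem:insert}
For every choice of signs, $v+\sum\pm w_{t_0,x_0}$ is the velocity of a flow of size $(\Xi,CE)$. This flow has the same $\mu$, and it equals the given flow for $t\notin[\frac12,1]$.
\end{lem}

\begin{proof}
Given the first line of \eqref{ER}, the second is equivalent to $D_t\kappa+R:\nb v+\dv\varphi=\mu$. So the system is invariant under Galilean changes of frame, under scaling, and under adding constants to $p$. Near one support we may thus assume $\Xi=E=1$, $(t_0,x_0)=0$, $v(0,0)=0$ and $p(0,0)=0$. With $w=\pm\dv S$, keep $p$ and set
\begin{gather*}
\tilde v=v+w,\qquad\tilde R=R+R',\qquad R'=\pm\partial_tS+v\otimes w+w\otimes v+w\otimes w,\\
\tilde\kappa=\kappa+\kappa',\qquad\kappa'=v\cdot w+\tfrac12|w|^2,\qquad
\tilde\varphi=\varphi+\big(\tfrac12|v|^2+p-\kappa\big)w-Rw-R'\tilde v .
\end{gather*}
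The first line of \eqref{ER} is immediate. The second holds with the same $\mu$, because
\[\cD[\tilde v,p]-\cD[v,p]=\partial_t\kappa'+\dv(\kappa'\tilde v)+\dv\big[(\tfrac12|v|^2+p)w\big].\]
All changes are supported in $\supp S$. On this set, the functions $F$ with $\nb^{\le2}F$ and $\nb^{\le1}D_tF$ bounded form an algebra. It contains $v$, since $D_tv=\dv R-\nb p$ and $v(0,0)=0$. It also contains $p,R,\kappa,\varphi$ and all smooth functions. Replacing $D_t$ by $D_t+w\cdot\nb$ changes only the constants. This gives the size bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Fix $\alpha'\in(\alpha,1/15)$. We will choose $\Lambda_1$ large, then an integer $\Lambda\gg\Lambda_1$, and then $k_0$ large. Put
\[\Xi_k=\Lambda^k,\qquad E_k=\Lambda^{-2\alpha k},\qquad\tau_k=\Lambda^{-(1-\alpha)k}.\]
Start at $k=k_0$ with the zero flow. Take $t_1=\infty$ in the conservative case and $t_1=1$ in the dissipative case.

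Given a flow of size $(\Xi_k,E_k)$, apply Lemma \ref{lem:insert}. For each $t_0$, select the $\Xi_k^3$ signs from a fixed set of at least $\exp(\Xi_k^3/8)$ words, any two of which differ in at least a quarter of their entries. Such a set exists by greedy selection, since a Hamming ball of that radius contains at most a fraction $\exp(-\Xi_k^3/8)$ of all words. So stage $k$ offers at least $\exp(c\Lambda^{(4-\alpha)k})$ choices.

Regard the result as a flow of size $(\Lambda_1\Xi_k,CE_k)$, and apply Proposition \ref{prop:isett} with ratio $\Lambda/\Lambda_1$. Since $\alpha'>\alpha$, the output has size $(\Xi_{k+1},E_{k+1})$ when $\Lambda$ is large.

The velocities $v_k$ converge uniformly to a limit $v$, with $\|v-v_k\|_\infty\le CE_k^{1/2}$ and $\|\nb_{t,x}v_k\|_\infty\le C\Xi_kE_k^{1/2}$. So the limits are bounded in $C^\alpha_{t,x}$. The errors tend to zero uniformly. Hence $v$ solves \eqref{euler}, with $-\cD[v,p]=\lim\mu_k\ge0$. By (b) this measure does not depend on the choices, and it vanishes if $t_1=\infty$. For large $k_0$ the sum of the $\tau_k$ is small. Then all limits agree for $t\le0$ by (c), and they vanish for $t\ge2$ if $t_1=1$.

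Let two sequences of choices first differ at stage $k$, at the time $t_0$. Let $\phi$ be the difference of the two inserted fields at that time. Then
\[cE_k\le\|\phi\|_2^2\le CE_k,\qquad\|\nb\phi\|_1\le C\Xi_kE_k^{1/2}.\]
Use the second bound in (a) at stage $k$, and the uniform bounds at later stages. The limits satisfy
\[\int\phi\cdot(v-v')(t_0)\ge\big(c-C\Lambda_1^{-1}-C\Lambda^{-\alpha}\big)E_k ,\]
where $c$ and $C$ do not depend on large $\Lambda_1,\Lambda$. Thus $\|v-v'\|_{C([0,1];L^2)}\ge c'\Lambda^{-\alpha k}$.

The map from choices to solutions is therefore injective as well as continuous, and its image $\cS$ is a Cantor set. Give $\cS$ the image of the uniform product measure. A set of diameter below $c'\Lambda^{-\alpha k}$ has measure at most $\exp(-c\Lambda^{(4-\alpha)k})$. So a set of small diameter $\ve$ has measure at most $\exp(-c''\ve^{-s})$. This gives the lower bounds for the entropy and the order. Theorem \ref{thm:upper} gives the upper bounds.

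When $t_1=1$, the family contains nonzero solutions that vanish for $t\ge2$. Their energy is not constant, so the common dissipation measure is nonzero.
\end{proof}

The restriction $\alpha<1/15$ enters only through Proposition \ref{prop:isett}. A version of that proposition with a larger exponent would extend Theorem \ref{thm:three} by the same proof.

\begin{thebibliography}{HQSZ}\small
\bibitem[BGS]{BGS} C. Bardos, Y. Guo, W. Strauss, Stable and unstable ideal plane flows, \emph{Chinese Ann. Math. Ser. B} 23 (2002).
\bibitem[CFMS]{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera, A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation, arXiv:2404.15995.
\bibitem[CZZ]{CZZ} A. Cheskidov, Z. Zeng, D. Zhang, Admissible solutions of the Euler equations, arXiv:2610.22491.
\bibitem[Ch]{Ch} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
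\bibitem[Co]{Co} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655, arXiv:2611.10211.
\bibitem[CET]{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem[DK]{DK} C. De Lellis, H. Kwon, On non-uniqueness of H\"older continuous globally dissipative Euler flows, arXiv:2006.06482.
\bibitem[DS]{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010).
\bibitem[EN]{EN} K.-J. Engel, R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem[GKN]{GKN} V. Giri, H. Kwon, M. Novack, The $L^3$-based strong Onsager theorem, arXiv:2305.18509.
\bibitem[HQSZ]{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552; Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
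\bibitem[HW]{HW} W. Hurewicz, H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.
\bibitem[I]{I} P. Isett, Nonuniqueness and existence of continuous, globally dissipative Euler flows, \emph{Arch. Ration. Mech. Anal.} 244 (2022); numbering as in arXiv:1710.11186.
\bibitem[Kl]{Kl} B. Kloeckner, A generalization of Hausdorff dimension applied to Hilbert cubes and Wasserstein spaces, \emph{J. Topol. Anal.} 4 (2012).
\bibitem[KT]{KT} A. N. Kolmogorov, V. M. Tikhomirov, $\ve$-entropy and $\ve$-capacity of sets in function spaces, \emph{Uspekhi Mat. Nauk} 14 (1959).
\bibitem[Lo]{Lo} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, \emph{Tellus} 21 (1969).
\bibitem[MR]{MR} A. A. Mailybaev, A. Raibekas, Spontaneously stochastic Arnold's cat, \emph{Arnold Math. J.} 9 (2023).
\bibitem[V]{V} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426, arXiv:1805.09440.
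\bibitem[Y]{Y} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).
\end{thebibliography}
\end{document}
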